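\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\Pf}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\inv}{inv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

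\begin{document}

\title[Two quantifier blocks]{Two quantifier blocks determine a finitely generated field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two finitely generated fields of characteristic $\ne 2$
that satisfy the same $\forall\exists$ sentences are isomorphic.
In fact, each such field $K$ is singled out among all finitely generated fields
by one $\exists\forall$ sentence together with one $\forall\exists$ sentence,
and this quantifier complexity is optimal.
The main step is the construction of a polynomial over $K$
that has no zero in $K$ but has a zero in every proper finite extension of $K$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

\subsection{Theorems on isomorphism types and finite extensions}

Dittmann and Pop~\cite{DP} showed that the first-order theory
of a finitely generated field of characteristic $\ne 2$
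determines it up to isomorphism among finitely generated fields.
How much of the theory is needed?
Existential sentences, which ask whether a variety has a rational point,
are not enough: they do not separate $\Q$ from $\Q(t)$.
The next level consists of the sentences asking whether
every rational point of one variety lifts to a rational point of another.
We show that this level already suffices.

Formulas are in the language of rings,
and have no parameters unless we say so.
A formula is \defi{$\forall\exists$} if it consists of
a block of universal quantifiers, then a block of existential quantifiers,
then a quantifier-free formula;
\defi{$\exists\forall$} formulas are defined dually.

\begin{theorem}\label{T:axiom}
Let $K$ be a finitely generated field of characteristic $\ne 2$.
There are an $\exists\forall$ sentence $\sigma$
and a $\forall\exists$ sentence $\delta$
such that a finitely generated field satisfies $\sigma \wedge \delta$
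if and only if it is isomorphic to $K$.
\end{theorem}

\begin{corollary}\label{C:AE}
Finitely generated fields of characteristic $\ne 2$
that satisfy the same $\forall\exists$ sentences are isomorphic.
\end{corollary}

Neither $\sigma$ nor $\delta$ can be dispensed with in general:
see Section~\ref{S:negative}.

With sentences of these two shapes it is not hard to say that a field
is a finite extension of a copy of $K$.
The difficulty is to say that the extension is trivial,
with no quantifier alternation left to spend.
The following theorem does this.

\begin{theorem}\label{T:polynomial}
Let $K$ be a finitely generated field of characteristic $\ne 2$.
There is a polynomial $f \in K[x_1,\ldots,x_m]$, for some $m$,
that has no zero in $K^m$
but has a zero in $L^m$ for every finite extension $L \ne K$.
\end{theorem}

For global fields we can do more, and in every characteristic.

\begin{theorem}\label{T:degree}
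Let $k$ be a global field and let $D \ge 1$.
There is an affine $k$-scheme $X$ of finite type such that
for every finite extension $F$ of $k$,
\[
        X(F) \ne \emptyset \quad\Longleftrightarrow\quad [F:k] > D.
\]
\end{theorem}

\begin{remark}
Mazur and Rubin~\cite{MR} call a $K$-variety
\defi{diophantine-stable} for $L/K$ if it acquires no new points over $L$.
They prove, under a hypothesis on endomorphisms,
that simple abelian varieties and curves of positive genus over number fields
are diophantine-stable for many cyclic extensions.
The evident way for stability to fail for all $L$
is for the variety to contain a dense open subset of the line.
The hypersurface $f=0$ of Theorem~\ref{T:polynomial} contains no such curve,
since it has no $K$-point,
and yet it is diophantine-stable for no proper finite extension.
\end{remark}

\subsection{Questions}

\begin{question}
Do Theorems \ref{T:axiom} and~\ref{T:polynomial} hold in characteristic~$2$?
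\end{question}

Our proofs do not cover this case,
because they use a local-global principle for quadratic forms
at places of odd residue characteristic.

\begin{question}
Which finitely generated fields are singled out
by a $\forall\exists$ sentence alone?
\end{question}

\subsection{Structure of this paper}

Section~\ref{S:previous} reviews the history
and states the results that we quote.
Section~\ref{S:global} uses the reciprocity law for the Brauer group
to measure the degree of an extension of global fields by an existential sentence.
To use this in higher dimension we specialize.
Section~\ref{S:constants} constructs an existentially definable set of constants
that is large enough for Hilbert's irreducibility theorem,
and Section~\ref{S:residue} expresses, again existentially,
that the residue field at the specialization has large degree.
Section~\ref{S:proofs} deduces the theorems,
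and Section~\ref{S:negative} shows that fewer quantifiers will not do.

\section{Previous work}\label{S:previous}

\begin{definition}
The \defi{Kronecker dimension} $\dim K$ of a finitely generated field $K$
is the Krull dimension of any finitely generated ring with fraction field $K$.
Thus the finite fields have dimension $0$
and the global fields have dimension $1$.
\end{definition}

The problem of whether elementarily equivalent finitely generated fields
are isomorphic was formulated by Pop~\cite{Pop2002},
who proved that such fields embed in each other.
For global fields, Rumely's definability results~\cite{Rumely}
lead to a single sentence determining the field.
Pop~\cite{Pop2017} obtained such a sentence in dimension $2$.
Dittmann and Pop~\cite{DP} treated all dimensions,
assuming resolution of singularities in characteristic $2$ and dimension $>3$.
They define the prime divisors of $K$ by a formula,
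and then follow a strategy of Scanlon~\cite{Scanlon}
that passes through a bi-interpretation of $K$ with $\Z$.
See~\cite{DFI} for recent analogues for finitely generated algebras.
The sentences produced in this way are not of the shape in Theorem~\ref{T:axiom}.
Our proof shares with~\cite{DP} the use of Theorems
\ref{T:dimension} and~\ref{T:Hasse} below,
but it does not interpret arithmetic.

We write $\Pf{a_1,\ldots,a_r}$ for the \defi{$r$-fold Pfister form}
$\langle 1,-a_1\rangle \otimes \cdots \otimes \langle 1,-a_r\rangle$.
In characteristic $\ne 2$ it is isotropic if and only if
the cup product of the classes of the $a_i$ vanishes
in Galois cohomology with coefficients $\Z/2$ \cite{OVV}.

\begin{theorem}[{\cite[\S1]{Pop2002}}]\label{T:dimension}
Let $L$ be a finitely generated field of characteristic $\ne 2$
and dimension $d$.
Every $(d+2)$-fold Pfister form over $L$ is isotropic over $L(\sqrt{-1})$.
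If $d \ge 1$, some $(d+1)$-fold Pfister form over $L$
is anisotropic over $L(\sqrt{-1})$.
\end{theorem}

The next statement is a consequence of the higher Hasse principles
of Jannsen and of Kerz and Saito; compare \cite[\S3]{DP}.
Call a place of a global field \defi{odd}
if it is finite and has odd residue characteristic.

\begin{theorem}\label{T:Hasse}
Let $L$ be a finitely generated extension of transcendence degree $n$
of a global field $k$ of characteristic $\ne 2$.
Let $u,b \in k^\times$ be such that $\Pf{u,b}$ is isotropic
at each place of $k$ that is not odd,
and let $c_1,\ldots,c_n \in L^\times$.
If $\Pf{u,b,c_1,\ldots,c_n}$ is anisotropic over $L$,
then it is anisotropic over the henselization of $L$
at some valuation that is nontrivial on $k$.
\end{theorem}

\begin{proof}
We may replace $k$ by its algebraic closure in $L$.
The form defines a nonzero class in $H^{n+2}(L,\Z/2)$.
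By~\cite{Jannsen}, this group injects into
the product of the groups $H^{n+2}(Lk_v,\Z/2)$ over the places $v$ of $k$.
So the class survives over some $Lk_v$, and $v$ must be odd.

Let $M$ be a finitely generated extension of $k_v$
of transcendence degree $j \ge 1$.
By Gabber's theorem~\cite{IT}, some extension $M'/M$ of odd degree
has a regular model that is proper and flat over the valuation ring of $k_v$.
By Kato's conjecture for this model, proved in~\cite{KS},
each nonzero class in $H^{j+2}(M',\Z/2)$
has nonzero residue along some prime divisor.
Either the divisor lies over $v$,
or its residue field has transcendence degree $j-1$ over $k_v$
and we repeat the argument with the residue.
If we reach $j=0$, we use the unique extension of $v$.
The composite of the valuations encountered, restricted to $L$,
has the required property.
\end{proof}

Finally, we need two facts about elliptic curves over finite fields.
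For a curve in Weierstrass form, let $z$ be the function $y/x$,
which has a simple pole at the origin.

\begin{theorem}[{\cite[Lemmas 4.1, 4.3 and 4.5]{Poonen2007}}]\label{T:finite fields}
Let $E$ be an ordinary elliptic curve over $\F_q$, and let $R=\End E$.
\begin{enumerate}
\item\label{I:generate}
For each $\eta>0$ there are infinitely many primes $r$
such that the proportion of points of $E(\F_{q^r})$
that generate the $R$-module $E(\F_{q^r})/E(\F_q)$ is at least $1-\eta$.
\item\label{I:sums}
Fix $c \ge 1$.
If $r$ is large and $G$ is a subgroup of index at most $c$ in $E(\F_{q^r})$,
then every element of $\F_{q^r}$ equals $z(P)+z(P')$
for some $P,P' \in G$ that are not poles of $z$.
\end{enumerate}
\end{theorem}

\section{Measuring the degree of a global field}\label{S:global}

Valuations of a global field are normalized to have value group $\Z$.
For a central simple algebra $A$ of odd prime degree $\ell$ over a global field,
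let $\Ram A$ be the finite set of places at which $A$ does not split.
These places are all finite.
Put
\[
        T(A) := \{ \Trd(x) - \ell : x \in A,\ \Nrd(x)=1 \}.
\]
Traces of elements of norm $1$ were used to detect integrality
in~\cite{Poonen2009} and~\cite{Koenigsmann} for quaternion algebras,
and in~\cite{Dittmann} for algebras of prime degree.
The following weak form of those results is enough for us.

\begin{lemma}\label{L:traces}
Let $A$ be as above, over the global field $F$, and let $y \in F$.
\begin{enumerate}
\item If $y \in T(A)$, then $v(y) \ge 0$ for all $v \in \Ram A$.
\item If $v(y)>0$ for all $v \in \Ram A$, then $y \in T(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of reduced norm $1$ in a local division algebra is integral,
which gives (1).
For (2), choose $\pi \in F$ with $v(\pi)=1$ for all $v \in \Ram A$, and let
\[
        g(X) := (X-1)^\ell - yX^{\ell-1} + (y+\pi)X.
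\]
An element of $A$ with reduced characteristic polynomial $g$
has norm $1$ and trace $\ell+y$.
If $A$ is split, the companion matrix is such an element.
Otherwise $g(X+1)$ is an Eisenstein polynomial at every $v \in \Ram A$.
Then $F[X]/(g)$ is a field of degree $\ell$ that splits $A$,
so it embeds in $A$.
\end{proof}

For the rest of this section, fix a global field $k$, an integer $D \ge 1$,
and the following data:
\begin{itemize}
\item A prime $\ell > \max(D,2)$ different from $\Char k$.
Let $k'=k(\zeta)$ for a primitive $\ell$-th root of unity $\zeta$.
Over an extension of $k'$, the symbol $(a,b)$
denotes the cyclic algebra of degree $\ell$ defined using $\zeta$.
\item A finite place $\pp \nmid \ell$ of $k$,
and $h \in k^\times$ whose only zero is $\pp$.
Let $P$ be the set of places of $k'$ above $\pp$.
\item A finite place $\qq \nmid \ell$ of $k'$ outside $P$,
and $m \in k'^\times$ whose only zero is $\qq$ and which is a unit at $P$.
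Let $S$ consist of $\qq$ and the places of $k'$ dividing $\ell$, if any.
\item A central simple $k'$-algebra $A_0$ of degree $\ell$
with $\Ram A_0 = S \cup P$.
It exists because $\ell \ge 3$ and $\#(S \cup P) \ge 2$.
\item Elements $a_0,b_0 \in k'^\times$ of positive valuation
at each place of $S \cup P$,
such that $(a_0,b_0)$ is ramified at $\qq$ and at no other place of $S$.
They exist by weak approximation.
\item An element $\varepsilon \in k'^\times$ that is a unit at $P$
and satisfies $v(\varepsilon) > v(\ell^2 a_0 b_0)$ for $v \in S$.
\end{itemize}
For $N \ge 1$, let $\nu_N(z)$ be the statement,
about an element $z$ of a finite extension $F'$ of $k'$,
that there exist $a,b \in F'^\times$ with
\begin{equation}\label{E:anchor}
        \frac{a-a_0}{\varepsilon},\ \frac{b-b_0}{\varepsilon} \ \in\ T(A_0 \otimes F')
\end{equation}
and
\begin{equation}\label{E:support}
        a,\quad b,\quad \frac{m^N h^{\ell+2}}{ab},\quad \frac{m^N z^{\ell+2}}{ab}
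        \ \in\ T\bigl((a,b)\bigr).
\end{equation}
This is the solvability of a system of polynomial equations over $k'$
that does not depend on $F'$.

\begin{lemma}\label{L:some place}
If $[F':k'] < \ell$ and $\nu_N(z)$ holds in $F'$,
then $v(z)>0$ for some place $v$ of $F'$ above $\pp$.
\end{lemma}

\begin{proof}
All local degrees are less than $\ell$,
so $A_0 \otimes F'$ is ramified at every place above $S \cup P$.
By \eqref{E:anchor}, Lemma~\ref{L:traces} and Hensel's lemma,
$a/a_0$ and $b/b_0$ are local $\ell$-th powers at the places above $S$.
The invariants of $(a,b)$ at these places therefore add up to
$[F':k'] \inv_\qq(a_0,b_0)$, which is nonzero.
By the reciprocity law, $(a,b)$ is ramified at some place $v$ not above $S$.

Since $v \nmid \ell$, the elements $a$ and $b$ are not both units at $v$.
By \eqref{E:support} both are integral at $v$, so $v(ab)>0$.
Also $v(m) \le 0$.
The last two conditions in \eqref{E:support} now give $v(h)>0$ and $v(z)>0$,
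and the first of these inequalities says that $v$ is above $\pp$.
\end{proof}

The converse requires no bound on the degree.

\begin{lemma}\label{L:witness}
Given $z_0 \in k^\times$, the following holds for all large $N$.
Let $F'$ be any finite extension of $k'$, and let $z \in F'$.
If $v(z)=v(z_0)$ for all $v$ above $\qq$,
and $v_0(z)>0$ for some $v_0$ above $\pp$,
then $\nu_N(z)$ holds in $F'$.
\end{lemma}

\begin{proof}
Take $N$ so large that $m^N h^{\ell+2}/(a_0b_0)$ and $m^N z_0^{\ell+2}/(a_0b_0)$
vanish at $\qq$.
Let $\alpha$ be the Brauer class over $F'$
that has the same invariants as $(a_0,b_0)$ at the places above $S$,
has minus the sum of these as its invariant at $v_0$,
and is split elsewhere.

Choose $a \in F'$ very close to $a_0$ above $S$,
and of valuation $1$ at each place above $P$.
The field $F'(a^{1/\ell})$ splits $\alpha$ locally everywhere,
so $\alpha=(a,b)$ for some $b$.
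We may multiply $b$ by any norm from $F'(a^{1/\ell})$.
Above $S$ the quotient $b/b_0$ is a local norm,
and above $P$ the $\ell$-th powers are local norms.
By weak approximation in $F'(a^{1/\ell})$,
we may thus assume that $b$ is very close to $b_0$ above $S$,
and that $1 \le v(b) \le \ell$ for all $v$ above $P$.

The two elements in \eqref{E:anchor} now vanish
at every place above $S \cup P$.
The four elements in \eqref{E:support} vanish above $\qq$, by the choice of $N$,
and at $v_0$, since $v_0(ab) \le \ell+1$.
The class $\alpha$ is split at all other places.
Apply Lemma~\ref{L:traces}(2).
\end{proof}

\begin{proposition}\label{P:degree}
There is a finite system of polynomial equations over $k$
that is solvable in a finite extension $F$ of $k$ if and only if $[F:k]>D$.
\end{proposition}

\begin{proof}
Let $\OO_\pp \subset k$ be the valuation ring of $\pp$,
let $Q=\#(\OO_\pp/h\OO_\pp)$, and let $M=Q^{D(D+2)}$.
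Fix distinct $c_0,\ldots,c_M \in k$ vanishing at all places of $S$.
Choose $N$ so that Lemma~\ref{L:witness} applies to each of the elements
$h^{D+2}/(c_i-c_j)$ with $i \ne j$.

Consider the following statement about $F$:
there exist distinct $x_0,\ldots,x_M \in F$
such that, in each field factor $F'$ of $F \otimes_k k'$,
\begin{equation}\label{E:count}
        x_i \in T(A_0 \otimes F') \ \text{ for all $i$,}
        \qquad
        \nu_N\!\left(\frac{h^{D+2}}{x_i-x_j}\right) \ \text{ for all $i \ne j$.}
\end{equation}
A system of equations is solvable in every factor
exactly when it is solvable in $F \otimes_k k'$.
Expanding in a basis of $k'/k$,
we see that the statement is the solvability in $F$ of a fixed system over $k$.

Let $d=[F:k]$, and let $\OO$ be the integral closure of $\OO_\pp$ in $F$.
It is free of rank $d$ over $\OO_\pp$.

Suppose that $d \le D$ and that \eqref{E:count} holds.
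Then $[F':k'] \le d < \ell$.
Lemma~\ref{L:traces}(1) gives $x_i \in \OO$,
and Lemma~\ref{L:some place} shows that the $x_i$
are pairwise incongruent modulo $h^{D+2}\OO$.
But there are only $Q^{d(D+2)} \le M$ residue classes, a contradiction.

Suppose that $d>D$.
Then $h\OO/h^{D+2}\OO$ has $Q^{d(D+1)} > M$ elements.
By weak approximation, choose $x_0,\ldots,x_M \in h\OO$ in distinct classes,
with $x_i$ very close to $c_i$ at the places of $F$
lying over the places of $k$ below $S$.
Then \eqref{E:count} holds by Lemmas \ref{L:traces}(2) and~\ref{L:witness}.
\end{proof}

\section{Constants for Hilbert's irreducibility theorem}\label{S:constants}

In this section and the next, $K$ is a finitely generated field
of characteristic $\ne 2$ and dimension $n+1$, with $n \ge 1$.
The method of obtaining constants from an elliptic curve that gains no points
in $K$ is due to Denef~\cite{Denef};
we use it in the form developed in \cite{KimRoush}, \cite{MB}
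and~\cite{Poonen2007}.
Our goal is the following.

\begin{proposition}\label{P:constants}
There are a global subfield $k \subset K$ with $K/k$ separable,
and an existential formula with parameters in $k$,
defining a subset $\Lambda(L)$ of each extension $L$ of $k$,
with the following properties.
\begin{enumerate}
\item\label{I:algebraic}
Every element of $\Lambda(K)$ is algebraic over $k$.
\item\label{I:large}
For any finite set of finite places of $k$,
the set $\Lambda(k)$ has elements that are arbitrarily large at all of them.
\item\label{I:Hilbert}
If $g \in k(\lambda_1,\ldots,\lambda_m)[X]$ is monic, irreducible and separable,
then it stays irreducible over $k$ under some specialization
of $(\lambda_1,\ldots,\lambda_m)$ to a point of $\Lambda(k)^m$.
\end{enumerate}
\end{proposition}

\subsection{Irreducibility from congruences}

The next lemma is the standard deduction of Hilbert's theorem
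from the Chebotarev density theorem.

\begin{lemma}\label{L:congruences}
Let $k$ be a global field, and let $g$ be as in
Proposition~\ref{P:constants}\eqref{I:Hilbert}.
There are a finite separable extension $k_1/k$,
a finite set $\Sigma$ of places of $k_1$, and an integer $c$,
with the following property.
For $j=1,\ldots,c$, let $e_j \colon k_1 \to \kappa_j \cup \{\infty\}$
be a place not in $\Sigma$, with values in a sufficiently large finite field $\kappa_j$.
Then there are $\alpha_j \in \kappa_j^m$ such that $g$ stays irreducible
at every $a \in k^m$ satisfying $e_j(a)=\alpha_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $M$ be the splitting field of $g$ over $k(\lambda)$,
let $k_1$ be the algebraic closure of $k$ in $M$,
and let $C_1,\ldots,C_c$ be the conjugacy classes of $G:=\Gal(M/k_1(\lambda))$.
For suitable $\Sigma$, the extension $M/k_1(\lambda)$ spreads out
to an \'etale $G$-cover of an open subscheme $U$ of affine $m$-space
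over the $\Sigma$-integers,
such that the cover has geometrically irreducible fibres over the base.
We may assume that the coefficients of $g$ are regular on $U$
and that its discriminant is invertible there.
If $\kappa_j$ is large, the Lang--Weil estimates give
$\alpha_j \in U(\kappa_j)$, lying over $e_j$, with Frobenius class $C_j$.

Let $a$ be as in the statement,
and let $\Delta \subseteq \Gal(M/k(\lambda))$ be a decomposition group at $a$.
Then $\Delta \cap G$ meets every $C_j$.
A finite group is not the union of the conjugates of a proper subgroup,
so $G \subseteq \Delta$.
Since $a$ is $k$-rational, $\Delta$ also maps onto $\Gal(k_1/k)$.
Hence $\Delta$ is the whole group, and it is transitive on the roots of $g$.
\end{proof}

\subsection{Construction of the set of constants}

\begin{proof}[Proof of Proposition~\ref{P:constants} in characteristic $0$]
Let $k=\Q$.
By \cite[Lemma~3.2]{Poonen2007}, a special case of \cite[Lemma~11.1]{MB},
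there is an elliptic curve $E$ over $\Q$ of positive rank
all of whose $K$-points are algebraic over $\Q$.
Let $\Lambda(L)$ be the set of quotients $z(P)/z(P')$,
where $P,P' \in E(L)$ are neither zeros nor poles of $z$.
Then \eqref{I:algebraic} is clear.

Let $p_1,\ldots,p_c$ be distinct primes.
Each $E(\Q_{p_j})$ has a subgroup of finite index isomorphic to $\Z_{p_j}$.
So the closure of an infinite cyclic subgroup of $E(\Q)$
in $\prod_j E(\Q_{p_j})$ is open.
Since $1/z$ is a local parameter at the origin,
its values on $E(\Q)$ are dense in a neighbourhood of $0$ in $\prod_j \Q_{p_j}$.
Hence $\Lambda(\Q)$ is dense in $\prod_j \Q_{p_j}$.
This gives \eqref{I:large}.
It also gives \eqref{I:Hilbert}, by Lemma~\ref{L:congruences}
applied to places above distinct large primes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:constants} in characteristic $p>2$]
Choose a separating transcendence basis of $K/\F_p$,
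and let $\tilde k$ be the algebraic closure in $K$
of the field generated by its first member.
Then $K/\tilde k$ is regular.
Let $E \colon y^2=f(x)$ be an ordinary elliptic curve over $\F_p$.
We twist it as in \cite[Lemma~4.7]{Poonen2007}.
Choose $s \in \tilde k$ with a simple pole at a place
where the Albanese variety of $K/\tilde k$ has good reduction.
The curve
\[
        E_s \colon\ f(s)\,y^2=f(x)
\]
has bad reduction at that place,
so it is not an isogeny factor of the Albanese variety.
Therefore $E_s(K)=E_s(\tilde k)$.
Let $k=\F_p(s)$.
Since $s$ has a simple pole, $\tilde k/k$ is separable, and hence so is $K/k$.

Write $z=y/x$ on $E_s$ too,
and let $\Lambda(L)$ be the set of sums $z(P)+z(P')$,
where $P,P' \in E_s(L)$ are not poles of $z$.
Then \eqref{I:algebraic} holds.

Identify $k$ with the subfield $\F_p(x)$ of $\F_p(E)$.
Since $E$ is ordinary, all its endomorphisms are defined over $\F_p$.
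Each nonzero $\phi \in R:=\End E$ gives a point
$P_\phi := (x \circ \phi,\ (y \circ \phi)/y)$ of $E_s(k)$, and
\begin{equation}\label{E:evaluate}
        z(P_\phi) = (z \circ \phi)/y \quad\text{in } \F_p(E).
\end{equation}
In particular $E_s(k)$ is infinite.
By compactness, it has nonzero points arbitrarily close to the origin
at any finitely many places.
For such a point $P$, the element $2z(P) \in \Lambda(k)$ is large at those places.
This proves \eqref{I:large}.

For \eqref{I:Hilbert}, take $k_1$, $\Sigma$ and $c$ from Lemma~\ref{L:congruences}.
Let $C \to E$ be the cover whose function field is
a compositum of $k_1$ and $\F_p(E)$ over $k$,
and let $\F_q$ be the field of constants of $C$.
By the Weil bounds, the proportion of points of $E(\F_{q^r})$
that lift to $C(\F_{q^r})$ is bounded away from $0$ for large $r$.
So Theorem~\ref{T:finite fields}\eqref{I:generate} provides
distinct, arbitrarily large primes $r_1,\ldots,r_c$
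and points $P_j \in E(\kappa_j)$, where $\kappa_j := \F_{q^{r_j}}$, such that
\begin{itemize}
\item $R P_j + E(\F_q) = E(\kappa_j)$ and $2P_j \ne 0$, and
\item $P_j$ lifts to a point of $C(\kappa_j)$
that induces a place $e_j \notin \Sigma$ of $k_1$.
\end{itemize}
By Lemma~\ref{L:congruences}, it is enough to show that
for any $\beta_j \in \kappa_j$ there is $a \in \Lambda(k)$
with $e_j(a)=\beta_j$ for all $j$.

Let $\pi \in R$ be the $q$-power Frobenius.
The group
\[
        G_j := (\pi-1)R P_j = (\pi-1)E(\kappa_j)
\]
has index $\#E(\F_q)$ in $E(\kappa_j)$.
By Theorem~\ref{T:finite fields}\eqref{I:sums},
we can write $y(P_j)\beta_j = z(Q_j)+z(Q_j')$ with $Q_j,Q_j' \in G_j$.
The point $(\pi-1)P_j$ is killed by $1+\pi+\cdots+\pi^{r_j-1}$,
and these $c$ elements are pairwise comaximal in $\Z[\pi]$
because the $r_j$ are distinct primes.
The Chinese remainder theorem gives $\phi,\phi' \in (\pi-1)R$
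with $\phi(P_j)=Q_j$ and $\phi'(P_j)=Q_j'$ for all $j$.
By \eqref{E:evaluate}, the element $a=z(P_\phi)+z(P_{\phi'})$ is as required.
\end{proof}

\section{Passing to a residue field}\label{S:residue}

\subsection{The sentence}

Take $k$ and $\Lambda$ from Proposition~\ref{P:constants},
and let $\tilde k$ be the algebraic closure of $k$ in $K$.
Let $t=(t_1,\ldots,t_n)$ be a separating transcendence basis of $K/k$,
and put $D:=[K:k(t)]$.

\begin{lemma}\label{L:ball}
After translating $t$ by an element of $k^n$,
we can find an odd place $\pp$ of $k$, a $k$-embedding $\tilde k \subset k_\pp$,
and $\varepsilon \in k^\times$, with the following property.
If $a \in \tilde k^n$ and $|a_i|_\pp \le |\varepsilon|_\pp$ for all $i$,
then there are a field $F$ with $\tilde k \subseteq F \subset k_\pp$ and $[F:k] \le D$,
and a $\tilde k$-embedding
\[
        K \hookrightarrow F((\tau_1))\cdots((\tau_n)),
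        \qquad t_i-a_i \mapsto \tau_i.
\]
\end{lemma}

\begin{proof}
Choose a dense open $U \subseteq \Aff^n_{\tilde k}$
and a finite \'etale cover $Y \to U$ with function field $K$.
Its degree is $D/[\tilde k:k]$.
After a translation, $0 \in U$.
The residue field of a point of $Y$ above $0$ is finite and separable over $k$,
so it embeds in $k_\pp$ for some odd place $\pp$.
This fixes $\tilde k \subset k_\pp$ and gives a point of $Y(k_\pp)$ above $0$.
By the implicit function theorem,
every $a \in \tilde k^n$ close enough to $0$
is the image of a point of $Y(k_\pp)$.
Let $F$ be the residue field of the underlying closed point of $Y$.
Then $[F:k] \le D$, and the completed local ring there is
$F[[t_1-a_1,\ldots,t_n-a_n]]$.
\end{proof}

Fix these data, and a second odd place $\pp'$ of $k$.
Choose $u \in k$ that is a unit with nonsquare residue at both $\pp$ and $\pp'$.
The quaternion algebra ramified exactly at $\pp$ and $\pp'$ is split by $k(\sqrt{u})$.
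So there is $b \in k^\times$ such that $\Pf{u,b}$
is anisotropic exactly at $\pp$ and $\pp'$.
Let $X$ be the affine $k$-scheme defined by the system
of Proposition~\ref{P:degree} for $k$ and $D$,
with equations $f_1(x)=\cdots=f_r(x)=0$.

Given a tuple $a=(a_1,\ldots,a_n)$, abbreviate $t_i-a_i$ by $\tau_i$.
Let $\beta(y;a)$ be the formula saying that there is a nonzero $c \in \Lambda$
such that
\[
        s := 1+\frac{\tau_1}{\tau_1^2-u}\left(\frac{y}{c}\right)^2
\]
is defined and nonzero, and $\Pf{u,b,s,\tau_2,\ldots,\tau_n}$ is isotropic.
Let $\Psi$ be the sentence saying that there are
$\lambda_1,\lambda_1',\ldots,\lambda_n,\lambda_n' \in \Lambda$
and tuples $x=(x_j)$ and $y=(y_{hi})$ such that, with
\begin{equation}\label{E:centre}
        a_i := \varepsilon\left(\frac{1}{\lambda_i^2-u}+\frac{1}{\lambda_i'^2-u}\right),
\end{equation}
all the formulas $\beta(x_j;a)$ and $\beta(y_{hi};a)$ hold, and
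\begin{equation}\label{E:congruence}
        f_h(x) = \sum_{i=1}^n \tau_i y_{hi} \qquad (h=1,\ldots,r).
\end{equation}
This is an existential sentence with parameters in $K$.
Informally, it says that $X$ has a point modulo $t-a$.

\begin{proposition}\label{P:false}
The sentence $\Psi$ is false in $K$.
\end{proposition}

\begin{proof}
Suppose that it is true.
The $\lambda_i$ and $\lambda_i'$ lie in $\tilde k \subset k_\pp$,
by Proposition~\ref{P:constants}\eqref{I:algebraic}.
Since $u$ has nonsquare residue,
$1/(\lambda^2-u)$ is integral for every $\lambda \in k_\pp$.
So Lemma~\ref{L:ball} applies to $a$, and embeds $K$ in
$\Omega := F((\tau_1))\cdots((\tau_n))$.
Let $v$ be the henselian valuation of rank $n$ on $\Omega$ with residue field $F$.
Its least positive value is $v(\tau_1)$.

We claim that $\beta(y;a)$ implies $v(y) \ge 0$ for $y \in K$.
The witness $c$ lies in $\tilde k^\times$.
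If $v(y)<0$, then the second summand of $s$ has value $v(\tau_1)+2v(y)<0$.
Hence $s$ equals $-u\tau_1$ times a square of $\Omega$,
and the form in $\beta$ becomes $\Pf{u,b,-u\tau_1,\tau_2,\ldots,\tau_n}$.
Since $\Pf{u,b}$ is anisotropic over $F \subset k_\pp$,
Springer's theorem on complete discretely valued fields, applied $n$ times,
shows that this form is anisotropic over $\Omega$.
This proves the claim.

So all $x_j$ and $y_{hi}$ are $v$-integral,
and \eqref{E:congruence} shows that $x$ reduces to a point of $X(F)$.
This is impossible, because $[F:k] \le D$.
\end{proof}

\subsection{Bounded functions on a finite extension}

Let $L$ be a finite extension of $K$.
Let $W$ be the set of valuations of $L$, of any rank,
that restrict to $\pp$ or $\pp'$ on $k$
and in whose residue field $u$ is not a square.
Define
\[
        R := \{ y \in L : \text{there is $c \in k^\times$ with
        $w(cy) \ge 0$ for all $w \in W$} \}.
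\]
This is a $k$-algebra.
It is integrally closed in $L$,
being a localization of an intersection of valuation rings.
(If $W$ is empty, then $R=L$.)
For $w \in W$ and $\tau \in L$, considering the cases $w(\tau) \ge 0$
and $w(\tau)<0$ separately gives
\begin{equation}\label{E:bounded}
        w\left(\frac{1}{\tau^2-u}\right) \ge 0
        \qquad\text{and}\qquad
        w\left(\frac{\tau}{\tau^2-u}\right) \ge 0.
\end{equation}

\begin{lemma}\label{L:beta}
If $a \in k^n$ and $y \in R$, then $\beta(y;a)$ holds in $L$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:constants}\eqref{I:large},
there are infinitely many $c \in \Lambda(k)$ with $w(y/c)>0$ for all $w \in W$.
Choose one for which $s \ne 0$.
Suppose that $\Pf{u,b,s,\tau_2,\ldots,\tau_n}$ is anisotropic over $L$.
By Theorem~\ref{T:Hasse}, it is anisotropic over the henselization $L_w$
at some valuation $w$ that is nontrivial on $k$.
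Then $\Pf{u,b}$ is anisotropic over $L_w$.
So $w$ lies over $\pp$ or $\pp'$, and $u$ is not a square in the residue field;
that is, $w \in W$.
By \eqref{E:bounded} we get $w(s-1)>0$, so $s$ is a square in $L_w$.
This contradicts the anisotropy.
\end{proof}

\begin{lemma}\label{L:lifting}
Let $a \in k^n$, and let $\theta \in L$ be integral over $k[t]$.
Put $\tau_i^* := \tau_i/(\tau_i^2-u)$,
and let $I$ be the ideal of $R$ generated by $\tau_1^*,\ldots,\tau_n^*$.
Then $I \subseteq \sum_i \tau_i R$, and there is a $k$-algebra homomorphism
\[
        k[t,\theta]/(\tau_1,\ldots,\tau_n) \longrightarrow R/I.
\]
\end{lemma}

\begin{proof}
By \eqref{E:bounded}, the elements $\tau_i^*$ and
$e_i := u/(u-\tau_i^2)$ lie in $R$, and $\tau_i^* \in \tau_i R$.
The identity
\[
        e_i(1-e_i) = -u\,(\tau_i^*)^2
\]
shows that each $e_i$ is idempotent modulo $I$.
We prove the assertion with $I$ enlarged to
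\[
        I := (\tau_1^*,\ldots,\tau_n^*,\ 1-e_1,\ldots,1-e_n),
\]
and from now on $I$ denotes this larger ideal, in the statement as well.
Since $1-e_i=\tau_i\tau_i^*$, it is still contained in $\sum_i \tau_i R$.

Let $e=e_1\cdots e_n$.
The localization $R[1/e]$ is integrally closed in $L$
and contains $\tau_i=-u\tau_i^*/e_i$.
So it contains $k[t,\theta]$, and each $\tau_i$ lies in $IR[1/e]$.
Since $e \equiv 1 \pmod I$, we have $R[1/e]/IR[1/e]=R/I$.
The inclusion $k[t,\theta] \subseteq R[1/e]$ induces the homomorphism.
\end{proof}

\begin{proposition}\label{P:true}
The sentence $\Psi$ is true in every finite separable extension $L \ne K$.
\end{proposition}

\begin{proof}
Write $L=k(t,\theta)$ with $\theta$ integral over $k[t]$.
The minimal polynomial $g(t,Z) \in k[t][Z]$ of $\theta$ is separable,
of degree $[L:k(t)]>D$.

For the moment regard the $\lambda_i$ and $\lambda_i'$ in \eqref{E:centre}
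as indeterminates, and put $\xi_i=1/(\lambda_i^2-u)$.
The field $k(\lambda_i,\lambda_i')$ is obtained from $k(a_i,\xi_i)$
by adjoining square roots of
\[
        u+\frac{1}{\xi_i} \qquad\text{and}\qquad u+\frac{1}{a_i/\varepsilon-\xi_i}.
\]
As functions of $\xi_i$, these have simple zeros and poles at four distinct points.
Hence $k(\lambda_i,\lambda_i')$ is a regular extension of $k(a_i)$,
and $k(\lambda,\lambda')$ is a regular extension of $k(a)$.
So $g(a,Z)$ is irreducible over $k(\lambda,\lambda')$.

By Proposition~\ref{P:constants}\eqref{I:Hilbert},
we can specialize the $\lambda_i$ and $\lambda_i'$ to elements of
$\Lambda(k) \subseteq \Lambda(L)$ so that $g(a,Z)$ is irreducible over $k$.
Then
\[
        F := k[t,\theta]/(\tau_1,\ldots,\tau_n) = k[Z]/(g(a,Z))
\]
is a field of degree greater than $D$ over $k$, and so $X(F) \ne \emptyset$.
Let $I$ be the ideal generated by the $\tau_i^*$ and the $\tau_i\tau_i^*$,
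as in the proof of Lemma~\ref{L:lifting}.
The homomorphism $F \to R/I$ gives a point of $X(R/I)$.
Lift its coordinates to elements $x_j \in R$.
Since $I \subseteq \sum_i \tau_i R$,
there are $y_{hi} \in R$ satisfying \eqref{E:congruence}.
The formulas $\beta(x_j;a)$ and $\beta(y_{hi};a)$ hold by Lemma~\ref{L:beta}.
\end{proof}

\section{Proofs of theorems}\label{S:proofs}

Theorem~\ref{T:degree} is a restatement of Proposition~\ref{P:degree}.

\begin{proof}[Proof of Theorem~\ref{T:polynomial}]
We first find an existential sentence with parameters in $K$
that is false in $K$ and true in every finite extension $L \ne K$.
If $K=\F_q$, use $(\exists x)\; x^q \ne x$.
If $K$ is a global field, use Theorem~\ref{T:degree} with $k=K$ and $D=1$.
If $\dim K \ge 2$ and $\Char K=0$,
use $\Psi$, by Propositions \ref{P:false} and~\ref{P:true}.
If $\dim K \ge 2$ and $\Char K=p>2$,
let $\omega_1,\ldots,\omega_N$ be a basis of $K$ over $K^p$.
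By Mac Lane's criterion, $L/K$ is inseparable if and only if
the form $\sum_i \omega_i x_i^p$ has a nontrivial zero in $L$.
Use the disjunction of this condition with $\Psi$.

Over fields, an existential sentence is equivalent
to the solvability of a finite system of equations.
Let $B(x,y)$ be a binary form with no nontrivial zero in $K$.
Replacing two equations $g=g'=0$ by $B(g,g')=0$
creates no solutions in $K$ and destroys none in $L$.
By repeating this we arrive at a single polynomial $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:axiom}]
If $K=\F_q$, say that there are at least $q$ elements and at most $q$ elements.
So let $d:=\dim K \ge 1$.
Take $f$ from Theorem~\ref{T:polynomial}.
By Theorem~\ref{T:dimension}, choose $c_0,\ldots,c_d \in K^\times$
such that $\Pf{c_0,\ldots,c_d}$ is anisotropic over $K(\sqrt{-1})$.
Let $A$ be a finitely generated subring of $K$, with fraction field $K$,
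that contains $1/2$, the $c_i^{\pm 1}$, and the coefficients of $f$.
Since $A$ is finitely presented,
a homomorphism from $A$ to a field is given by a tuple
satisfying finitely many equations over $\Z$.

Let $\sigma$ say of a field $L$ that there is a homomorphism $\iota\colon A \to L$
such that $\Pf{\iota c_0,\ldots,\iota c_d}$ is anisotropic over $L(\sqrt{-1})$
and $\iota f$ has no zero in $L$.
Let $\delta$ say that every $(d+2)$-fold Pfister form over $L$
is isotropic over $L(\sqrt{-1})$.
Isotropy over $L(\sqrt{-1})$ is an existential condition,
since it means having a nontrivial zero over $L[Z]/(Z^2+1)$.
So $\sigma$ is $\exists\forall$ and $\delta$ is $\forall\exists$.
Both hold in $K$.

Let $L$ be a finitely generated field in which both hold,
and let $\iota$ be a witness for $\sigma$.
Then $\Char L \ne 2$.
By Theorem~\ref{T:dimension}, the fraction field of $\iota(A)$
has dimension at least $d$.
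A proper quotient of the domain $A$ has Krull dimension less than $d$,
so $\iota$ is injective, and it extends to an embedding of $K$ in $L$.
By $\delta$ and Theorem~\ref{T:dimension}, we have $\dim L \le d$.
Thus $L$ is a finite extension of $\iota(K)$.
Since $\iota f$ has no zero in $L$,
Theorem~\ref{T:polynomial} gives $L=\iota(K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:AE}]
The negation of an $\exists\forall$ sentence is $\forall\exists$.
So two fields with the same $\forall\exists$ theory
agree on both sentences of Theorem~\ref{T:axiom}.
\end{proof}

\begin{remark}
Taking $L=K$ in the proof of Theorem~\ref{T:axiom} shows that
the witnesses for $\sigma$ are the restrictions to $A$ of the automorphisms of $K$.
Thus the orbit of a generating tuple of $A$ under the automorphism group of $K$
is defined by a single universal formula.
\end{remark}

\section{Negative results for fewer quantifiers}\label{S:negative}

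We close with two standard observations,
which show that Theorem~\ref{T:axiom} and Corollary~\ref{C:AE} are optimal.
By the first, no infinite finitely generated field is singled out
by an $\exists\forall$ sentence,
and $\Q(t)$ is not singled out by a $\forall\exists$ sentence either.

\begin{proposition}
Let $K$ be an infinite field.
Every $\exists\forall$ sentence true in $K$ is true in $K(t)$.
Equivalently, every $\forall\exists$ sentence true in $K(t)$ is true in $K$.
\end{proposition}

\begin{proof}
A solution in $K(t)$ of a system of equations and inequations over $K$
specializes to a solution in $K$ at all but finitely many values of $t$.
So a universal formula satisfied by a tuple in $K$
is still satisfied by that tuple in $K(t)$.
\end{proof}

The only role of $\delta$ in Theorem~\ref{T:axiom} is to bound the dimension,
so $\sigma$ alone singles out an infinite $K$
among the finitely generated fields of its dimension.
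Even in this restricted class one alternation is necessary.

\begin{proposition}
There are nonisomorphic finitely generated fields of characteristic $0$
with the same dimension and the same existential theory.
\end{proposition}

\begin{proof}
Let $\Z/47$ permute the variables of $L=\Q(x_1,\ldots,x_{47})$ cyclically,
and let $K$ be the fixed field.
Swan~\cite{Swan} proved that $K$ is not purely transcendental over $\Q$,
so $K$ is not isomorphic to $L$.
But $K \subset L$, and a transcendence basis of $K$ gives an embedding of $L$ in $K$.
Existential sentences are preserved by embeddings.
\end{proof}

\end{document}
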